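\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\DE}{\mathbf{DE}}
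\newcommand{\MEM}{\mathbf{MEM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\Hpar}{H_{\mathrm{par}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\CH}{CH}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\nopagebreak\smallskip}

\title[Mixed elliptic motives and the motivic t-structure]{Mixed elliptic motives and the motivic t-structure in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motivic t-structure exists on the tensor category of Voevodsky motives generated by the universal elliptic curve over $\CM_{1,m}\otimes\BF_q$, and on the one generated by certain non-isotrivial elliptic curves over $\BF_q(t)$. The heart is Tannakian with reductive quotient $\GL_2$. We also obtain the conjectures of Beilinson and Parshin for $\overline{M}_{1,m}$ over finite fields.
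\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The category $\DA_c(S)$ of constructible motives over a scheme $S$ is expected to carry a t-structure for which the realisation functors are t-exact. For $1$-motives this is a theorem. Pepin Lehalleur defined the t-structure in \cite{PL1}, he and Vaish showed that it respects compact objects \cite{PL2,Vaish}, and the exactness of realisations is proved in \cite{PL2}. But $1$-motives are not closed under tensor products, so this does not yet produce a motivic Galois group. Here we construct the motivic t-structure on the whole rigid tensor category $\DE(S)$ generated by a non-isotrivial elliptic curve $E/S$, for a class of pairs $(S,E)$ which includes the following.
\begin{itemize}
\item The universal elliptic curve over $\CM_{1,m}\otimes\BF_q$, for all $m\geq1$ and all $q$.
\item Over the field $\BF_q(t)$, the quadratic twist by $\BF_{q^2}$ of the Hesse cubic $x^3+y^3+z^3=txyz$ if $q\equiv1\bmod 3$, and of the Legendre curve $y^2=x(x-1)(x-t)$ if $q\equiv 1\bmod 4$.
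\end{itemize}
The $\ell$-adic realisation computes all morphisms in $\DE(S)$, and it is t-exact and conservative (Theorem \ref{main} \ref{comparison}, \ref{tstructure}). The heart is neutral Tannakian with reductive quotient $\GL_2$, and $\DE(S)$ is its derived category when $\dim S\leq 1$ (Theorem \ref{main} \ref{tannaka}, \ref{derived}). There is also a constructible version over a complete curve (Theorem \ref{main} \ref{constructible}).

In concrete terms, all powers of the above curves over $\BF_q(t)$ satisfy the Beilinson--Soul\'e vanishing conjecture, and rational and numerical equivalence agree on them (Corollary \ref{cor:powers}). Over a finite field, the rational higher Chow groups of $\overline{M}_{1,m}$ vanish and its Chow ring is tautological, for every $m$ (Corollary \ref{cor:moduli}). Over $\BC$ the last assertion fails for $m\geq 11$, because of the holomorphic forms attached to cusp forms.

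Mixed elliptic motives were studied by Goncharov \cite{Goncharov}. Candidates for the abelian category were built by Patashnick \cite{Patashnick}, Kimura and Terasoma \cite{KT} and Cao \cite{Cao}; their expected properties depend on a vanishing conjecture for all powers of $E$. Hain and Matsumoto \cite{HM} define universal mixed elliptic motives through realisations in order to avoid that conjecture. The unconditional tensor categories of mixed motives known to us come from Artin--Tate motives \cite{Levine,DG} or from abelian varieties over finite fields \cite{Kahn}, and their reductive quotients have commutative identity component. To our knowledge, Theorem \ref{main} gives the first examples where this is not so, and the first cases of the vanishing conjecture for a curve without complex multiplication. (A general proof of the Tate conjecture is claimed in \cite{Sun}. We have not checked it and do not use it.)

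The difficulty is to control the motivic cohomology of the motives of cusp forms modulo $p$. Following Soul\'e, Geisser and Kahn \cite{Soule,Geisser,Kahn}, we look for a polynomial equation satisfied by Frobenius modulo rational equivalence. Kahn gets such equations from finite dimensionality, which is not known for these motives. We get them from the Eichler--Shimura congruence and from relations between Hecke correspondences in Chow groups. The relations come from spaces of Heisenberg-equivariant quasi-maps between two varying elliptic curves (Lemma \ref{lemma:quasimap}). Riemann--Roch supplies one relation in each degree from a certain bound on, and this bound matches the dimension of the space of cusp forms exactly. Quasi-maps are borrowed from mirror symmetry \cite{Givental,CKM}, where elliptic targets are known to produce modular forms \cite{MRS}. Relations of a similar kind are due to Borcherds for divisors \cite{Borcherds} and to Du for Heegner cycles on a Kuga--Sato variety \cite{Du}; we do not use them.

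We do not treat characteristic zero, or arbitrary elliptic curves in characteristic $p$. The construction uses that elliptic normal curves of degree $3$ and $4$ are complete intersections, and the quadratic twist serves to exclude Tate classes in the motives of cusp forms of odd weight.

\section{Conventions}

We fix distinct primes $p$ and $\ell$, and $\BF$ denotes a field with $q=p^a$ elements. Motives and Chow groups have rational coefficients. We use the six operations on $\DA_c(-)$, its continuity and its comparison with Voevodsky's categories \cite{CD}, and the realisation $R_\ell$, which commutes with the six operations \cite{Ayoub}. Motives are covariant, $M^c$ is the motive with compact support, and correspondences go from the first factor to the second. On a quotient stack $[T/\Gamma]$ with $\Gamma$ finite, motives and sheaves are $\Gamma$-equivariant objects on $T$.

If Frobenius acts on a finite dimensional $\BQ_\ell$-vector space $H$, we write $H^{(1)}$ for the generalised eigenspace of the eigenvalue $1$. This is an exact functor of $H$.

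\begin{defi}
Let $S$ be of finite type over $\BF$ and $\bar S=S\otimes_\BF\bar\BF$. For $M,N\in\DA_c(S)$, the \emph{comparison map} is
\[
\rho(M,N):\Hom(M,N)\otimes\BQ_\ell\ra\Hom_{\bar S}(R_\ell M,R_\ell N)^{(1)}.
\]
Over the generic point of $S$, we take the colimit of these maps over dense open subsets.
\end{defi}

Both sides are cohomological in each variable, so bijectivity for all shifts passes to the thick subcategories generated by $M$ and $N$. If $S$ is defined over a finite extension $\BF'$ of $\BF$, the map is the same whether it is formed over $\BF$ or over $\BF'$. If $\pi$ is finite \'etale and surjective, then $\rho(M,N)$ is a retract of $\rho(\pi^*M,\pi^*N)$.

\section{Recollections on elliptic motives}

Let $E/S$ be an elliptic curve. Let $V$ be the motive of the Deligne $1$-motive $[0\ra E]$, so that $V[1]$ is the motive attached to the sheaf $E\otimes\BQ$ and $R_\ell V$ is the rational Tate module. By \cite{Kunnemann,AHP},
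\[
M_S(E)\simeq\BQ\oplus V[1]\oplus\BQ(1)[2],\qquad \Lambda^2V\simeq\BQ(1),\qquad\Lambda^3V=0 .
\]
By the fundamental theorems of invariant theory, there is therefore a tensor functor $\Phi:\Rep(\GL_2)\ra\DA_c(S)$ which sends the standard representation to $V$. Put $V_k=\Sym^kV$. The irreducible representations go to the motives $V_k(n)$, to which we give the weight $-k-2n$.

\begin{defi}
The category $\DE(S)$ of \emph{elliptic motives} of $(S,E)$ is the thick subcategory of $\DA_c(S)$ generated by the $V_k(n)$ for $k\geq0$ and $n\in\BZ$.
\end{defi}

It is the smallest thick subcategory which contains $M_S(E)$ and is stable under tensor products and duals.

The group $\{\pm1\}^k\rtimes\mathfrak S_k$ acts on $E^k$. As in \cite{Scholl}, let $\eps$ be the idempotent attached to the character which is the product on $\{\pm 1\}^k$ and the signature on $\mathfrak S_k$. Then $\eps M_S(E^k)=\Lambda^k(V[1])=V_k[k]$.

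\begin{lemma}\label{lemma:alternating}
Multiplication by an integer $b$ on $E^k$ acts on $\eps M_S(E^k)$ as $b^k$. If $i:B\ra E^k$ is a closed subscheme, smooth over $S$, on which a non-trivial relation $\sum b_jP_j=0$ holds between the coordinates, then $\eps\circ M_S(i)=0$.
\end{lemma}
\begin{proof}
Let $B/S$ be smooth and $(P_1,\dots,P_k)\in E(B)^k$. The induced map $M_S(B)\ra\Lambda^k(V[1])$ is obtained from the diagonal of $B$ and the $k$ maps $M_S(B)\ra V[1]$ given by the $P_j$. It is additive in each $P_j$, and it is alternating because the diagonal is symmetric. So it depends linearly on $P_1\wedge\dots\wedge P_k\in\Lambda^k(E(B)\otimes\BQ)$.
\end{proof}

\begin{theo}[{Kimura \cite{Kimura}, Andr\'e--Kahn \cite[Proposition 9.1.14]{AK}}]\label{thm:nilpotence}
For an elliptic curve $E$ over a field, the homologically trivial endomorphisms of $\eps M(E^k)$ form a nilpotent ideal.
\end{theo}

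For $\kappa$ algebraic over $\BF_p$, let $\CA(\kappa)\subset\DA_c(\kappa)$ be the thick subcategory generated by the $M(A)(n)$, where $A$ is a product of elliptic curves over a finite extension of $\kappa$. It is a rigid tensor subcategory containing the Artin--Tate motives. By continuity and transfer, an object lies in $\CA(\kappa)$, or a morphism factors through an object of $\CA(\kappa)$, as soon as this is true over $\bar\BF_p$.

\begin{theo}[Spie\ss\ \cite{Spiess}, Kahn \cite{Kahn}]\label{thm:kahn}
Let $A$ be a product of elliptic curves over a finite field. Then $H^i(A,\BQ(n))=0$ for $i\neq 2n$, rational and numerical equivalence agree on $A$, and the cycle map identifies $\CH^n(A)\otimes\BQ_\ell$ with $H^{2n}(\bar A,\BQ_\ell(n))^{(1)}$.
\end{theo}

Thus $\rho$ is bijective on $\CA(\BF)$. With \cite{Jannsen}, it also follows that every object of $\CA(\BF)$ is a sum of shifts of simple Chow motives, each of which has cohomology in one degree. So $\CA(\BF)$ has a bounded t-structure for which every $R_\ell$ is t-exact and conservative.

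We turn to modular curves \cite{DR,KM}. Fix $\nu\in\{3,4\}$ prime to $p$, and put
\[
G=(\BZ/\nu)^2,\qquad r=\nu-2,\qquad e=6-\nu,\qquad\text{so that } re=\nu .
\]
Let $\bY$ be the moduli scheme over $\BZ[1/\nu]$ of elliptic curves with a level structure $\alpha:G\simeq E[\nu]$. Let $\CE$ be the universal curve and $\bX$ the compactification of $\bY$. Over a field containing a primitive $\nu$-th root of unity, $\bX$ has two components, distinguished by the Weil pairing. Each is a projective line with rational cusps, on which the Hodge bundle $\omega$ has degree $r$. We write $Y\subset X$ for one component of $\bY\subset\bX$.

For $k\geq1$, let $W=\CE^k$ be the fibre power over $\bY$. It is smooth of relative dimension $k+1$ over $\BZ[1/\nu]$. We keep the same letter for its base changes, and write $W_U$ for the part over an open subset $U$ of $\bY$. Put
\[
M_k=\eps M(W_{\BF_p})\in\DA_c(\BF_p).
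\]

\begin{lemma}\label{lemma:boundary}
Over $\bar\BF_p$, there is a smooth projective compactification $\overline W\ra\bX$ of $W$ such that, for every dense open $U\subset\bY$, the cones of $M(W_U)\ra M(\overline W)$ and $M(\overline W)\ra M^c(W_U)$ lie in $\CA(\bar\BF_p)$.
\end{lemma}
\begin{proof}
The curve $\CE$ extends to a regular surface over $\bX$ whose fibres at the cusps are $\nu$-gons. The $k$-th fibre power of this surface is a toroidal embedding of $W$ without self-intersections, and its boundary strata are tori. A regular projective subdivision \cite{KKMS} yields $\overline W$; compare \cite[Lemme 5.5]{Deligne_modular}. The new boundary strata are torsors under tori over the old ones, so they are again tori. Hence the motive of every closed fibre of $\overline W\ra\bX$ lies in $\CA(\bar\BF_p)$. Up to twist and shift, the two cones are the motive of a finite union of such fibres and its dual.
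\end{proof}

Let $T$ be the finite correspondence on $W$, over $\BZ[1/\nu]$, which sends $(E,\alpha,P)$ to the sum of the $(E',x\alpha,xP)$ over the isogenies $x:E\ra E'$ of degree $p$. It commutes with $\eps$ and acts on
\[
\Hpar=\mathrm{Im}\big(\eps H_c^{k+1}(W(\BC),\BQ)\ra\eps H^{k+1}(W(\BC),\BQ)\big).
\]
The Hodge piece $F^{k+1}$ of $\Hpar\otimes\BC$ is the space of cusp forms of weight $k+2$ on $\bY(\BC)$. Let $p_*=\pm p$ with the sign chosen so that $p_*\equiv1\bmod\nu$, and put $c=p\,p_*^k$. Let $\Fr$ be the Frobenius endomorphism of $W_{\BF_p}$.

\begin{theo}[Eichler, Shimura, Deligne \cite{Deligne_modular,Weil2}]\label{thm:ES}
On $M_k$, the endomorphism $\Fr$ is invertible and $T=\Fr+c\,\Fr^{-1}$. For every prime $\lambda\neq p$, the space $\Hpar\otimes\BQ_\lambda$ is isomorphic, compatibly with $T$, to its $\lambda$-adic analogue for $W_{\bar\BF_p}$. The eigenvalues of $\Fr$ on the latter have complex absolute value $p^{(k+1)/2}$.
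\end{theo}

Let us recall why the first assertion holds for motives. Modulo $p$, the moduli scheme of isogenies of degree $p$ is the reduced union of a Frobenius and a Verschiebung component. So $T=\Fr+\mathrm{Ver}$ as finite correspondences, the two terms commute, and $\mathrm{Ver}\circ\Fr$ is $p$ times the map
\[
(E,\alpha,P)\mapsto(E,p\alpha,pP)\simeq(E,\alpha,p_*P).
\]
By Lemma \ref{lemma:alternating}, it acts on $M_k$ as $c$.

\section{Mixed elliptic motives}

When $q\equiv1\bmod\nu$, we write $\CE^\chi$ for the quadratic twist of $\CE\ra Y_\BF$ by $\BF_{q^2}/\BF$, and $\chi$ for the corresponding Artin motive of rank one.

\begin{defi}\label{def:admissible}
A pair $(S,E)$ over $\BF$ is \emph{admissible} in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item\label{case:moduli} $S=\CM_{1,m}\otimes\BF$ with $m\geq1$, and $E$ is the universal curve.
\item\label{case:curve} $q\equiv1\bmod\nu$, the scheme $S$ is a smooth geometrically connected curve, and there is a finite \'etale morphism from a dense open subset of $Y_\BF$ to $S$ along which $E$ pulls back to $\CE^\chi$.
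\item\label{case:field} $(S,E)$ is the generic fibre of a pair as in \ref{case:curve}.
\end{enumerate}
\end{defi}

The Hesse pencil is $\CE$ for $\nu=3$. For $q\equiv1\bmod4$, the Legendre curve acquires its full $4$-torsion over $\BF(\sqrt t,\sqrt{t-1})$. This field has degree $24$ over $\BF(j)$, so it is the function field of $Y_\BF$ for $\nu=4$. The examples of the introduction are therefore admissible.

For the curve $\CE^\chi$, let $\DE_c(X)$ be the full subcategory of those $M\in\DA_c(X_\BF)$ for which there is a dense open $U\subset Y_\BF$ with $M|_U\in\DE(U)$ and $s^*M\in\CA(\kappa(s))$ for all points $s\notin U$.

\begin{theo}\label{main}
Let $(S,E)$ be an admissible pair.
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{comparison} The map $\rho(M,N)$ is bijective for all $M,N\in\DE(S)$.
\item\label{tstructure} The category $\DE(S)$ has a bounded t-structure, independent of $\ell$, for which $R_\ell$ and the tensor product are t-exact. The functor $R_\ell$ is conservative. The heart $\MEM(S)$ is of finite length, with simple objects the $V_k(n)$.
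\item\label{tannaka} The category $\MEM(S)$ is neutral Tannakian over $\BQ$, with group $\CU\rtimes\GL_2$ where $\CU$ is pro-unipotent. The functor from $\MEM(S)\otimes\BQ_\ell$ to lisse $\BQ_\ell$-sheaves on $S$ is fully faithful.
\item\label{derived} If $\dim S\leq1$, then $D^b(\MEM(S))\simeq\DE(S)$ and $\CU$ is free.
\item\label{constructible} Let $q\equiv 1\bmod\nu$. The category $\DE_c(X)$ is stable under tensor products and internal Homs, and $\rho$ is bijective on it. It has a bounded t-structure for which $R_\ell$ is conservative and t-exact, the target having its standard t-structure.
\end{enumerate}
\end{theo}

\begin{proof}
Case \ref{case:field} follows from case \ref{case:curve} by continuity, so we assume that $S$ is of finite type.

\step{First reductions:}

We show that \ref{comparison} implies \ref{tstructure}, \ref{tannaka} and \ref{derived}.

The geometric monodromy of $E$ is Zariski dense in $\SL_2$, by Igusa's theorem. So $H^0(\bar S,R_\ell V_k(n))^{(1)}$ vanishes unless $k=n=0$. By \ref{comparison}, the functor $\Phi$ is fully faithful and there are no morphisms of negative degree between objects of its image. By \cite[1.3.13, 1.3.14]{BBD}, the successive extensions of such objects form the heart of a bounded t-structure on the triangulated category which they generate; this is the argument used for Tate motives in \cite{Levine}. A triangulated category with a bounded t-structure is idempotent complete \cite{LeChen}, so this category is $\DE(S)$. The simple objects of the heart are the $V_k(n)$, whose realisations are non-zero lisse sheaves. Hence $R_\ell$ is t-exact and conservative. The heart is stable under tensor products and duals because the image of $\Phi$ is. This proves \ref{tstructure}.

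If $\CF$ is lisse and pure of weight $w$, then $H^1(\bar S,\CF)$ has weights $\geq w+1$ \cite[3.3.5]{Weil2}. So for simple objects $A$ and $B$, the group $\Ext^1(A,B)$ vanishes unless the weight of $B$ is smaller than that of $A$. It follows that every object of $\MEM(S)$ has a unique increasing filtration whose $w$-th graded piece is semisimple of weight $w$. This filtration is exact, and by uniqueness it is compatible with tensor products. The associated graded object defines an exact tensor functor $\MEM(S)\ra\Rep(\GL_2)$ retracting $\Phi$. As all simple objects come from $\GL_2$, the Tannakian group has the stated form. The morphisms of lisse sheaves $R_\ell M\ra R_\ell N$ form a subspace of the target of $\rho(M,N)$ which contains its image. This proves \ref{tannaka}.

If $\dim S=1$, then $S$ has a finite \'etale cover by an affine curve. By \ref{comparison}, we get $\Hom(M,N[i])=0$ for $M,N$ in the heart and $i\geq2$. The natural functor $D^b(\MEM(S))\ra\DE(S)$ is bijective on $\Ext^1$ and injective on $\Ext^2$. So $\Ext^2$ vanishes in $\MEM(S)$, hence so do all higher $\Ext$ groups, and the functor is an equivalence. Moreover $H^2(\CU,\BQ)=0$, so $\CU$ is free. This proves \ref{derived}.

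\step{Reduction to the motives of cusp forms:}

Put $M_k^\chi=(M_k)_\BF\otimes\chi^{\otimes k}$. We deduce \ref{comparison} and \ref{constructible} from the following statement.

\begin{claim}\label{claim}
If $q\equiv1\bmod\nu$, then $\rho(M_k^\chi,\BQ(n)[i])$ is bijective for all $k\geq1$ and all $n,i\in\BZ$.
\end{claim}

Assume that $q\equiv1\bmod\nu$. Let $\CG\subset\DA_c(\BF)$ be the thick subcategory generated by $\CA(\BF)$ and the $M_k^\chi(n)$. The dual of $M_k$ is $\eps M^c(W)$ up to twist and shift, so $\CG$ is stable under duality by Lemma \ref{lemma:boundary}. By Claim \ref{claim} and Theorem \ref{thm:kahn}, the maps $\rho(M,\BQ)$ and $\rho(\BQ,M)$ are bijective for $M\in\CG$.

We work with the curve $\CE^\chi$. Let $j:Y\ra X$ be the inclusion and $\sigma:X\ra\Spec\BF$ the structure map. The motive $(\sigma j)_\sharp V_k[k]$ is a summand of $M_k^\chi$ for $k\geq 1$, and it is mixed Tate for $k=0$. By duality, $\sigma_*j_*V_k\in\CG$. The sum of the stalks of $j_*V_k$ at the cusps is the cone of $\sigma_*j_!V_k\ra\sigma_*j_*V_k$, and this lies in $\CA(\BF)$ by Lemma \ref{lemma:boundary}. At a closed point $s$ of $Y$, purity gives $s^!V_k=s^*V_k(-1)[-2]\in\CA(\kappa(s))$.

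Consequently, for every dense open $U\subset Y$, the direct image to $X$ of an object of $\DE(U)$ lies in $\DE_c(X)$. So the objects satisfying the definition of $\DE_c(X)$ for a fixed $U$ form a recollement of $\DE(U)$ and $\prod_{s\notin U}\CA(\kappa(s))$. Stability under tensor products is clear. Stability under internal Homs follows by localisation in the first variable, since the objects on each stratum are dualisable. The category $\DE_c(X)$ is generated by the $j_*V_k(n)$ and by objects supported at closed points. So $\sigma_*$ sends it to $\CG$, and $\rho$ is bijective on it by adjunction.

In particular \ref{comparison} holds over every dense open $U\subset Y$, and therefore in case \ref{case:curve}, by finite \'etale descent. We can now glue the t-structures of $\DE(U)$ and of the $\CA(\kappa(s))$ by \cite[1.4.10]{BBD}. The same gluing for sheaves gives the standard t-structure, so $R_\ell$ is t-exact and conservative. These t-structures are then compatible as $U$ shrinks. This proves \ref{constructible}.

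In case \ref{case:moduli}, finite \'etale descent allows us to assume $q\equiv1\bmod\nu$. The curve $\CE^\chi$ defines a finite \'etale cover $Y\ra\CM_{1,1}\otimes\BF$. Let $Y_m$ be the pullback of $\CM_{1,m}$ to $Y$, with projection $g:Y_m\ra Y$. It is the complement in $(\CE^\chi)^{m-1}$ of a union of divisors whose intersections are all powers of $\CE^\chi$. By localisation, $g_\sharp\BQ\in\DE(Y)$. As $\rho(g^*M,g^*N)=\rho(g_\sharp\BQ\otimes M,N)$, statement \ref{comparison} holds over $Y_m$, hence over $S$.

\step{Reduction to an equation for Frobenius:}

We fix $k\geq1$. Let $d\in\{1,2\}$ be the order of $p$ modulo $\nu$. Let $\Pi\in\BQ[u]$ be the characteristic polynomial of $T^d$ on $\Hpar$, and put
\[
Q(u)=u^{d\deg\Pi}\;\Pi\big((u+c/u)^d\big)\in\BQ[u].
\]

\begin{lemma}\label{lemma:roots}
If $q=p^a\equiv1\bmod\nu$ and $Q(\beta)=0$, then $\beta^a\neq(-1)^kq^n$ for all $n\in\BZ$.
\end{lemma}
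\begin{proof}
Let $\lambda$ be the prime dividing $\nu$, and view $\beta$ in $\bar\BQ_\lambda$. By Theorem \ref{thm:ES}, there is an eigenvalue $\gamma$ of $\Fr$ on $\Hpar\otimes\BQ_\lambda$ with $(\beta+c/\beta)^d=(\gamma+c/\gamma)^d$. So $\beta^d$ is $\gamma^d$ or $(c/\gamma)^d$. Since $d$ divides $a$, we have $\beta^a\in\{\gamma^a,(c/\gamma)^a\}$. Both numbers have absolute value $q^{(k+1)/2}$, which settles the case of even $k$.

Let $k$ be odd. Let $\CF$ be the $k$-th symmetric power of the dual of the integral $\lambda$-adic Tate module of $\CE$, and let $\Lambda=H^1_c(\bY_{\bar\BF},\CF)$. The level structure makes $\CF/\nu$ constant. So $\Lambda/\nu\Lambda$ embeds equivariantly in a sum of copies of $H^1_c(\bY_{\bar\BF},\BZ/\nu)$. The Frobenius of $\BF$ acts trivially on this group, because the components of $\bX$ have genus zero and the cusps are rational. Hence $\gamma^a\equiv1\bmod\nu\bar\BZ_\lambda$. As $c^a\equiv1\bmod\nu$, we get $\beta^a\equiv1\bmod\nu\bar\BZ_\lambda$. But $-q^n\equiv-1$, and $2\notin\nu\bar\BZ_\lambda$.
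\end{proof}

\begin{lemma}\label{lemma:frobenius}
Some power of the endomorphism $Q(\Fr)$ of $M_k$ factors through an object of $\CA(\BF_p)$.
\end{lemma}

These two lemmas imply Claim \ref{claim}, as follows. The endomorphism $\Fr$ of $M_k$ acts on the source and the target of $\rho(M_k^\chi,\BQ(n)[i])$. Before tensoring with $\BQ_\ell$, the source is the part of $\eps H^i(W_{\BF_{q^2}},\BQ(n))$ on which the generator of $\mathrm{Gal}(\BF_{q^2}/\BF)$ acts by $(-1)^k$. The absolute $q$-Frobenius induces the Adams operation $\psi^q$ \cite{Hiller}, which is $q^n$ on this group. So $\Fr^a$ acts on the source as $(-1)^kq^n$. By the definition of $(-)^{(1)}$, this is also its only eigenvalue on the target. By Lemma \ref{lemma:roots}, the operator $Q(\Fr)$ is invertible on the kernel and the cokernel of $\rho$. By Lemma \ref{lemma:frobenius} and Theorem \ref{thm:kahn}, it is nilpotent on both. So both vanish.

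It remains to prove Lemma \ref{lemma:frobenius}.

\step{Reduction to relations between Hecke correspondences:}

Let $\Sigma_n\subset\bY\times\bY$ be the locus of pairs of curves related by an isogeny of degree at most $n$. It is closed, and finite over each factor \cite[6.5.1]{KM}. Over $\bar\BQ$ or $\bar\BF_p$, we use the following terms for cycles of dimension $k+1$ on $W\times W$.
\begin{itemize}
\item A cycle is \emph{decomposable} if it is a linear combination of exterior products.
\item A cycle is \emph{null} if it is supported over some $\Sigma_n$, and its fibre at the geometric generic point of each curve in $\Sigma_n$ is homologically trivial. Cycles supported over finitely many points are null.
\item A class in $\CH_{k+1}(W\times W)$ is \emph{negligible} if it is the class of the sum of a decomposable cycle and a null cycle.
\end{itemize}
These notions are preserved when $\eps$ is applied on either factor.

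Over $\bar\BQ\subset\BC$, fix a component $Y$. For $n\equiv1\bmod\nu$, consider the curve classifying a point $(E,\alpha)$ of $Y$ together with a cyclic isogeny $x:E\ra E'$ of degree $n$. It is irreducible, being the modular curve of $\Gamma(\nu)\cap\Gamma_0(n)$. By the Weil pairing, $(E',x\alpha)$ lies in $Y$. We thus obtain an irreducible curve $D_n\subset Y\times Y$. These curves are distinct, since $\Hom(E,E')=\BZ x$ at the generic point. Over $D_n$ lies the cycle of pairs $\big((E,\alpha,P),(E',x\alpha,xP)\big)$. We apply $\eps$ to it on both factors and call the result $C_n$.

Any isogeny compatible with the level structures of two points of $Y$ is of the form $bx$, where $b\equiv1\bmod \nu$ and $x$ is cyclic, compatible with the level structures, and of degree $\equiv1\bmod\nu$. Here we use that $(\BZ/\nu)^\times=\{\pm1\}$. By Lemma \ref{lemma:alternating}, replacing $x$ by $bx$ multiplies the class of $C_n$ by $b^k$.

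\begin{lemma}\label{lemma:hecke}
A rational linear combination of the $C_n$ which acts as zero on the cusp forms of weight $k+2$ is negligible.
\end{lemma}

Let us deduce Lemma \ref{lemma:frobenius}. Since $p^d\equiv1\bmod\nu$, the correspondence $\Theta=\eps\,\Pi(T^d)\,\eps$ preserves each component of $\bY_{\bar\BQ}$, and on each it is a linear combination of the $C_n$. It kills $\Hpar$. So $\Theta$ is negligible over $\bar\BQ$.

We specialise this relation at a place above $p$ of a number field over which it is defined \cite[\S20.3]{Fulton}. The class $\Theta$ specialises to the same polynomial in $T$, since $T$ is given by a finite flat correspondence. Decomposable cycles specialise to decomposable cycles, and cycles over finitely many points specialise to cycles of the same kind. Consider a cycle over a curve $D\subset\Sigma_n$ with homologically trivial generic fibre. We may compute its specialisation over the normalisation of the closure of $D$, which is finite over $\Sigma_n$, and then push forward. At a generic point of the special fibre, the local ring of this normalisation is a discrete valuation ring, over which $E^k\times E'^k$ is smooth and proper. So homological triviality is preserved there. We conclude that $\Theta$ is negligible over $\bar\BF_p$.

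We now work in the Verdier quotient $\DA_c(\bar\BF_p)/\CA(\bar\BF_p)$. By Lemma \ref{lemma:boundary}, the motives $M(W_U)$, $M(\overline W)$ and $M^c(W_U)$ are identified there. Every class in
\[
\CH_{k+1}(W\times W)=\Hom(M(W),M^c(W))
\]
thus defines an endomorphism of $M(W)$ in the quotient. For a finite correspondence, this is its usual action. For a decomposable class it is zero, since such a class factors through a sum of Tate motives. So $\Theta$ acts like a null cycle $Z=\eps Z\eps$. We show that this action is nilpotent.

Let $\overline Z$ be the closure of $Z$ in $\overline W\times\overline W$. Let $\Omega$ be an algebraic closure of $\bar\BF_p(t)$. For $y\in\bY(\Omega)$ lying over a generic point of $\bY$, let $i_y:E_y^k\ra\overline W_\Omega$ be the inclusion of the fibre. The composite $\overline Z_\Omega\circ i_y$ is the pullback of $\overline Z$ along the flat morphism $E_y^k\ra\overline W$. As $\Sigma_n$ is finite over both factors, we get an identity of correspondences
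\[
\overline Z_\Omega\circ i_y=\sum_{y'}i_{y'}\circ Z_{y,y'} .
\]
Here the sum is finite, each $y'$ again lies over a generic point, $E_{y'}$ is isogenous to $E_y$, and $Z_{y,y'}:\eps M(E_y^k)\ra\eps M(E_{y'}^k)$ is homologically trivial. We iterate this identity, and identify all the motives which occur with $\eps M(E_y^k)$ by means of isogenies. Theorem \ref{thm:nilpotence} then gives $\overline Z{}_\Omega^N\circ i_y=0$ for large $N$.

Take one $y$ for each component of $\bY$. Field extensions are injective on rational Chow groups, so $\overline Z{}^N$ vanishes on $W_U\times\overline W$ for some dense open $U$. Hence $\Theta^N$ is zero in the quotient, which means that it factors through an object of $\CA(\bar\BF_p)$. This property descends to $\BF_p$. By Theorem \ref{thm:ES}, we have $Q(\Fr)=\Fr^{d\deg\Pi}\,\Theta$ on $M_k$, and Lemma \ref{lemma:frobenius} follows.

\step{Counting cusp forms:}

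From now on we work over $\bar\BQ$, and $W$ denotes the part over the component $Y$. Lemma \ref{lemma:hecke} will follow from the next statement.

\begin{lemma}\label{lemma:quasimap}
Let $n\equiv1\bmod\nu$ with $n\geq rk$. Modulo negligible classes, $C_n$ is a rational linear combination of the $C_m$ with $m<n$.
\end{lemma}

A class $Z\in\CH_{k+1}(W\times W)$ induces a map $H_c^{k+1}(W)\ra H^{k+1}(W)$. We check that, for negligible $Z$, the class $\eps Z\eps$ kills $F^{k+1}H^{k+1}_c(W,\BC)$, and hence the cusp forms. For a decomposable class, the map factors through a Hodge structure of type $(j,j)$ with $2j=k+1$, and $j<k+1$. For a null cycle, note that the part of the cohomology of $W\times W$ relative to $Y\times Y$ cut out by $\eps\otimes\eps$ is a local system placed in degree $2k$. So the cycle class of $\eps Z\eps$ comes from the top Borel--Moore homology of the curve $\Sigma_n$ with coefficients in this local system. That group injects into the sum of the stalks at general points of the components, so the cycle class is zero.

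Next we check that the $C_m$ with $m<rk$ act linearly independently on cusp forms. We use the uniformisation $E_\tau=\BC/(\BZ+\BZ\tau)$ with level structure $(1/\nu,\tau/\nu)$. A cusp form $f=\sum_{j\geq 1} a_j(f)\exp(2\pi i j\tau/\nu)$ corresponds to $f(\tau)\,d\tau\,dz_1\cdots dz_k$. The correspondence defined by all level-preserving isogenies of degree $m$ has class $C'_m=\sum b^kC_{m/b^2}$, the sum being over the integers $b\equiv1\bmod\nu$ with $b^2\mid m$. It acts by
\[
f\longmapsto\sum_{\substack{gh=m,\ g,h\in\BZ\\ g\equiv h\equiv 1\bmod\nu}}\ \frac{g^{k+1}}{h}\sum_{b\bmod h}f\Big(\frac{g\tau+\nu b}{h}\Big).
\]
The first Fourier coefficient of this form is $a_m(f)$. Cusp forms are the sections of $\omega^k\otimes\Omega^1_X$, a line bundle of degree $rk-2$ on $X\simeq\BP^1$. So the functionals $a_1,\dots,a_{rk-1}$ are linearly independent. This proves the independence of the $C'_m$ with $m<rk$, and that of the $C_m$ follows by triangularity.

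By Lemma \ref{lemma:quasimap} and induction, any combination of the $C_n$ is congruent modulo negligible classes to a combination of the $C_m$ with $m<rk$. If the first acts as zero on cusp forms, so does the second, which is then the zero combination. This proves Lemma \ref{lemma:hecke}.

\step{Quasi-maps and the proof of Lemma \ref{lemma:quasimap}:}

Let $\pi:\CE\ra Y$ be the projection and $L=\CO(\nu[0])$. This line bundle embeds each fibre in $\BP^{\nu-1}$ as the intersection of $r$ hypersurfaces of degree $e$, that is, as a cubic or as the intersection of two quadrics. Put
\[
\CV=\pi_*L,\qquad\CK=\Ker(\Sym^e\CV\ra\pi_*L^e).
\]
These bundles have ranks $\nu$ and $r$. The group $G$ acts on $\CE$ by translations. Over a connected finite \'etale cover $\widetilde Y\ra Y$, its two generators lift to automorphisms of order $\nu$ of the total space of $L$. Their commutator is a primitive $\nu$-th root of unity, given by the Weil pairing. So they generate a finite Heisenberg group $H$, an extension of $G$ by $\mu_\nu$, whose centre $\mu_\nu$ acts on $L$ by scalar multiplication.

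Let $W^\circ\subset W$ be the open subset where
\begin{equation}\label{eq:open}
\nu(P_i-P_j)\neq0\quad(i\neq j),\qquad\nu^2(P_1+\dots+P_k)\neq0 .
\end{equation}
Tildes denote pullbacks to $\widetilde Y$. We work over $B=\widetilde W^\circ\times\widetilde W$. We write $E,L,P_i$ for the data coming from the first factor, and $E',L',P'_i,\CV',\CK'$ for those coming from the second. By \eqref{eq:open}, the $k\nu^2$ sections $P_i+\alpha(g)$ of $E$ are disjoint. Let $\Delta$ be the divisor which they form, and put $\CV'_i=\Ker(\CV'\ra P_i'^*L')$. Consider the sheaves on $B$
\begin{align*}
\CF&=\mathcal Hom_H(\CV',\pi_*L^n),\\
\CN&=\textstyle\bigoplus_{i=1}^k\mathcal Hom(\CV'_i,P_i^*L^n),\\
\CB&=\mathcal Hom_H\big(\CK',\pi_*(L^{en}(-\Delta))\big).
\end{align*}

The line bundle $L^{en}(-\Delta)$ has degree $e\nu(n-rk)\geq0$ on the fibres. If this degree is zero, it is non-trivial on every fibre, by the last condition in \eqref{eq:open}. So its $H^1$ vanishes on every fibre. This is the only use of the hypothesis $n\geq rk$. It follows that $\CF$, $\CN$ and $\CB$ are vector bundles whose formation commutes with base change.

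Since $n\equiv1\bmod\nu$, the centre of $H$ acts trivially on $\mathcal Hom(\CV',L^n)$ and on $\mathcal Hom(\CK',L^{en}(-\Delta))$. These bundles thus descend to $E/G$, and Riemann--Roch on $E/G$ gives
\[
\operatorname{rk}\CF=n,\qquad\operatorname{rk}\CN=k(\nu-1),\qquad\operatorname{rk}\CB=n-rk .
\]
We also have an exact sequence
\[
0\ra\CB\ra\mathcal Hom_H(\CK',\pi_*L^{en})\ra\bigoplus_{i=1}^k\mathcal Hom(\CK',P_i^*L^{en})\ra0 .
\]
Decomposing under $H$, we see that $\CF$, $\CN$ and the last two terms of this sequence are sums of exterior tensor products of bundles on the two factors of $B$. So the Chern classes of $\CF$, $\CN$ and $\CB$ lie in the subring of decomposable classes of $\CH^*(B)$.

Let $\BP(\CF)\ra B$ be the bundle of lines in $\CF$. Its points are the non-zero equivariant maps $s:\CV'\ra H^0(E,L^n)$ up to a scalar. Evaluating $s|_{\CV'_i}$ at $P_i$ gives a section of $\CN(1)$; let $Z_1$ be its zero scheme. On $Z_1$, the value of $s$ at $P_i$ factors through $P_i'^*L'$. So the restriction of $\Sym^es$ to $\CK'$ vanishes at each $P_i$, and by equivariance along $\Delta$. It thus defines a section of $\CB(e)$ on $Z_1$; let $Z\subset Z_1$ be its zero scheme. Applying the two localised top Chern classes in turn \cite[\S14.1]{Fulton}, we get a class $z\in\CH_*(Z)$ of dimension
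\[
(2k+2)+(n-1)-k(\nu-1)-(n-rk)=k+1 .
\]
Its image in $\CH_*(\BP(\CF))$ is $c_{\mathrm{top}}(\CB(e))\,c_{\mathrm{top}}(\CN(1))\cap[\BP(\CF)]$. By the projective bundle formula, its image in $\CH_{k+1}(B)$ is decomposable.

Represent $z$ by a cycle on $Z$, push this cycle to $W^\circ\times W$, and let $\zeta$ be its closure in $W\times W$. Then $\zeta$ is rationally equivalent to the sum of a decomposable cycle and a cycle supported on $(W\setminus W^\circ)\times W$. The complement of $W^\circ$ is a union of smooth $Y$-schemes, on each of which the $P_i$ satisfy a linear relation. By Lemma \ref{lemma:alternating}, the projector $\eps$ kills the class of the second cycle. Hence
\begin{equation}\label{eq:decomposable}
\text{the class of $\eps\zeta\eps$ is decomposable.}
\end{equation}

We now describe the geometric points of $Z$. Such a point $s$ defines a $G$-equivariant rational map $E\dashrightarrow\BP^{\nu-1}$ on whose image the equations $\CK'$ vanish. It extends to a $G$-equivariant morphism $f:E\ra E'$. As $G$ acts freely on $E'$, this morphism is not constant. So $f=x+t$, where $t\in E'$ and $x$ is an isogeny compatible with the level structures. We have $f^*L'=L^n(-A)$, where $A$ is the base divisor of $s$. Thus $\deg x\leq n$, with equality exactly when $A=0$. In particular, $Z$ lies over $\bigcup_{m\leq n}D_m$.

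Let $Z^\circ$ be the open part of $Z$ lying outside $\bigcup_{m<n}D_m$. On it we have $\deg x=n$ and $A=0$. So a point of $Z^\circ$ over a given point of $B$ amounts to a map $f=x+t$ of degree $n$ as above, such that $f(P_i)=P'_i$ for all $i$ and $f^*L'\simeq L^n$ as $H$-equivariant line bundles. Fix $x$. For each $t$, the bundle $f^*L'\otimes L^{-n}$ is $G$-equivariant of degree zero, and this defines a morphism $E'\ra\Pic^0(E/G)$. Its composite with pullback to $\Pic^0(E)$ is a translate of $\pm\nu x^\vee$. So the morphism is finite and surjective, and the set of allowed $t$ is finite and non-empty. The $P_i$ are free and determine the $P'_i$. Hence $Z^\circ$ has dimension $k+1$, and it dominates $D_n$.

Locally on $\BP(\CF)$, the second section extends from $Z_1$, and then $z$ is the localised top Chern class of a section of $\CN(1)\oplus\CB(e)$. Since $Z^\circ$ has the expected dimension, the restriction of $z$ to it is its fundamental cycle \cite[Proposition 14.1]{Fulton}. So the geometric generic fibre of $\zeta$ over $D_n$ is a non-zero effective sum of graphs of maps $(x+t)^{\times k}:E^k\ra E'^k$, where $x$ is the cyclic isogeny defining $C_n$.

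For $m\leq n$, the generic fibre of $\eps\zeta\eps$ over $D_m$ induces a map
\[
\Sym^kH_1(E,\BQ)\ra\Sym^kH_1(E',\BQ)
\]
which commutes with monodromy. The monodromy group has finite index in $\SL_2(\BZ)$. By Schur's lemma, this map is $c_m$ times the map induced by $C_m$, for some $c_m\in\BQ$. Translations act trivially on homology, so $c_n>0$. By construction, the cycle $\eps\zeta\eps-\sum_{m\leq n}c_mC_m$ is null. Together with \eqref{eq:decomposable}, this shows that $\sum_{m\leq n}c_mC_m$ is negligible. Lemma \ref{lemma:quasimap}, and with it the theorem, is proved.
\end{proof}

We end with three consequences.

\begin{cor}\label{cor:universal}
For $S=\CM_{1,1}\otimes\BF$, the group $\Ext^1(\BQ,V_k(n))$ is $\BQ$ if $k\geq2$ is even and $n=1$, and it is zero otherwise. The group $\CU$ is free, with one copy of $V_k(1)$ in its abelianisation for each even $k\geq 2$.
\end{cor}
\begin{proof}
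We apply Theorem \ref{main} \ref{comparison} and \ref{derived}. The group $H^1(\bar S,R_\ell V_k(n))$ vanishes for odd $k$, because of the automorphism $-1$. It vanishes for $k=0$, because the coarse space is the affine line. For even $k\geq2$, it is an extension of $\BQ_\ell(n-1)$, which is the contribution of the cusp, by the parabolic cohomology, which is pure of odd weight.
\end{proof}

\begin{cor}\label{cor:powers}
Let $(\Spec K,E)$ be as in Definition \ref{def:admissible} \ref{case:field}, and let $m\geq1$. Then $H^i(E^m,\BQ(n))=0$ for $i\leq0$ and $n>0$. Moreover, rational and numerical equivalence agree on $E^m$.
\end{cor}
\begin{proof}
We have $M(E^m)=\bigoplus_jh_j[j]$, where $h_j=\Lambda^j(V^{\oplus m})$ is pure of weight $-j$. By Theorem \ref{main} \ref{derived},
\[
H^i(E^m,\BQ(n))=\Hom(h_i,\BQ(n))\oplus\Ext^1(h_{i-1},\BQ(n)).
\]
This gives the vanishing. Let $N$ be a simple object of weight $-1$. For $U\subset Y$ dense open, the weight zero part of $H^1(\bar U,R_\ell N)$ is the parabolic cohomology. By Lemma \ref{lemma:roots}, Frobenius does not have the eigenvalue $1$ on it. So $\Ext^1(\BQ,N)=0$, and $\CH^n(E^m)=\Hom_{\GL_2}(h_{2n},\BQ(n))$. The intersection pairing between these spaces is perfect, because $\Rep(\GL_2)$ is semisimple.
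\end{proof}

\begin{cor}\label{cor:moduli}
Let $m\geq1$, and let $\overline M_{1,m}$ be the coarse moduli space of stable $m$-pointed curves of genus one over an algebraic extension of $\BF_p$. Then $\CH_j(\overline M_{1,m},i)=0$ for $i>0$. The group $\CH_j(\overline M_{1,m})$ is spanned by the classes of strata, and rational and numerical equivalence agree on it.
\end{cor}
\begin{proof}
By transfer and continuity, we may work over $\BF$ with $q\equiv1\bmod\nu$. Up to universal homeomorphism, each open stratum is obtained by finite group quotients from a product of spaces $\CM_{0,m'}$ and at most one space $Y_{m''}$. The former have mixed Tate motives. The proof of Theorem \ref{main} shows that $M(Y_{m''})\in\CG$, and $\CG$ is stable under duality and twists. By localisation, $M^c(\overline M_{1,m})\in\CG$. Hence
\[
\CH_j(\overline M_{1,m},i)\otimes\BQ_\ell\simeq H_{2j+i}\big(\overline M_{1,m}\otimes\bar\BF,\BQ_\ell\big)(-j)^{(1)} .
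\]
The moduli stack is smooth and proper over $\BZ$, so its homology is pure and agrees with that of the complex fibre. Purity gives the vanishing for $i>0$. By Petersen's theorem \cite{Petersen}, the even homology is spanned by the classes of strata. The remaining assertions follow from this and from Poincar\'e duality.
\end{proof}

\end{document}
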